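# Gains from Trade in Subadditive Markets via Virtual Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract**

The *gains from trade* of a market are the value that buyers receive minus the cost that sellers incur. Myerson and Satterthwaite (1983) show that a truthful, voluntary mechanism without a subsidy cannot realize all of them. Recent work shows that it can realize half, first in bilateral trade and then in matching markets and multi-parameter markets. To our knowledge, no constant fraction was known for general combinatorial valuations and many sellers, even for one submodular buyer with independent items.

We prove a constant bound for markets that are complement-free on both sides. There may be any number of buyers and sellers and any downward-closed feasibility constraint. Values are subadditive and costs are superadditive over independent items. In every such market there is a Bayesian incentive compatible, interim individually rational, strongly budget balanced mechanism that is a 320-approximation to the first-best gains from trade. When each seller owns one good and every assignment is feasible, we obtain a 20-approximation in which the buyers have dominant strategies. Independence cannot be dropped: one submodular buyer with correlated items can force a gap of $\Omega(\log m)$ with $m$ sellers.

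## 1 Introduction

A market maker who stands between privately informed buyers and sellers must get both sides to report truthfully and to participate, and must not lose money. These requirements rule out full efficiency even for one buyer and one seller (Myerson and Satterthwaite, 1983). The basic quantitative question is how the *second best*, the largest gains from trade under these requirements, compares with the unconstrained *first best*.

For single-parameter agents the answer is known. Deng et al. (2022) gave the first constant bound for bilateral trade, Fei (2022) improved it, and Liu et al. (2026a) showed that the worst-case ratio is exactly 2. Babaioff et al. (2026) gave a constant for matching markets, where the ratio is also 2 (Bei et al., 2026; Liu et al., 2026b).

For multi-parameter agents, Cai et al. (2021) gave polylogarithmic approximations for one constrained-additive buyer. The closest work to ours is that of Bergemann et al. (2026). They obtain the factor 2 in multi-parameter markets by analyzing the dual program, and they allow an agent's values to be arbitrarily correlated.

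These results leave open the standard valuation classes of combinatorial auctions: submodular, XOS and subadditive. Here the way in which goods from different sellers substitute for one another is itself private. Constant approximations are known for the easier objective of welfare with XOS buyers (Colini-Baldeschi et al., 2020). When many agents are complements, the gap in gains from trade can be exponential (Ezra et al., 2026). We study the complement-free case of the following problem.

**Definition 1 (Bayesian Combinatorial Trade Problem (BCTP))**
*Given,*

- *a set of buyers and a set of sellers,*
- *a downward-closed family of feasible sets of trades, and*
- *a distribution over each agent's valuation for sets of trades.*

*Goal: design a truthful, individually rational, budget balanced mechanism that approximates the first-best gains from trade.*

We adopt the *independent items* model of Rubinstein and Weinberg (2018), and prove the following.

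- If each seller owns one good, every assignment is feasible, and the buyers are subadditive over independent items, then BCTP has a 20-approximation that is dominant-strategy truthful for the buyers.
- If every agent is either subadditive over independent items, or additive with arbitrary correlation, then BCTP has a 320-approximation. The factor is 44 if one side is additive.
- For one submodular buyer with correlated items and $m$ sellers, the ratio can be $\Omega(\log m)$. So no constant guarantee that permits arbitrary correlation extends to these classes.

One step of our analysis follows Chawla, Hartline and Kleinberg (2007). They attack a multi-parameter pricing problem with virtual valuations, and they split the benchmark at a single threshold. The threshold is chosen so that items above it rarely compete with each other.

Section 3 uses such a threshold in markets with single-good sellers. The sellers' virtual costs serve as prices, and they capture the first best up to a sum of markups. One threshold per buyer then splits the markups into a part collected by unit-demand pricing and a part collected by an entry fee.

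Section 4 treats multi-parameter agents on both sides. It again uses virtual valuations, and separates a few exceptional items per agent. Two ideas are needed. First, the dual program lets us treat a small random set of sellers as if their costs were known, and we average each buyer's valuation over this set. The averaging loses nothing for subadditive buyers and changes nothing for single trades. Second, a covering lemma for product distributions bounds the buyers' information rents by a fraction of the surplus plus the value of a unit-demand market.

Section 5 gives the lower bound. Our results concern the existence of mechanisms. We do not claim polynomial running time or tight constants.

## 2 Notation and preliminaries

There is a finite set of *trades*, each between one buyer and one seller, and a downward-closed family $\mathcal F$ of feasible sets of trades, called *allocations*. We write $S_a$ for the trades in $S$ that involve agent $a$.

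Agent $a$ has a private type $t_a$ with distribution $f_a$, and types are independent across agents. Type spaces are finite with $f_a>0$, except in Corollary 22. The valuation $v_a(t_a,S)\in\mathbb R$ depends on $S$ only through $S_a$, and it is zero when $S_a=\emptyset$. A seller's valuation is the negative of her cost. Utilities are quasi-linear, and $v(\mathbf t,S)=\sum_a v_a(t_a,S)$.

### Subadditivity and independent items

**Definition 2** *Agent $a$ is* subadditive *if $v_a(t,S\cup S')\le v_a(t,S)+v_a(t,S')$ for all types $t$ and all disjoint $S,S'$ with $S\cup S'\in\mathcal F$. The agent is* additive *if equality always holds.*

**Definition 3 (Independent items)** *Agent $a$ has* independent items *if her trades can be labelled by items so that:*

- *no allocation contains two of her trades with the same label,*
- *her type is a vector of independent signals, one per item, and*
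- *$v_a(t,S)$ depends on $t$ only through the signals of the items that label $S_a$.*

In the usual market for goods, a trade gives one good to one buyer, and both parties label the trade by that good. Subadditivity then says that values are subadditive and costs are superadditive. The definitions are symmetric in buyers and sellers.

### The first and second best

A mechanism maps reports to a lottery over $\mathcal F$ and to payments. It is *valid* if it is Bayesian incentive compatible, gives every type non-negative interim utility, and has non-negative expected net revenue. Its gains from trade are $\mathbf E[v(\mathbf t,S)]$. Let $\mathrm{SB}$ be their maximum over valid mechanisms. For $\mathcal G\subseteq\mathcal F$, let

$$\mathrm{FB}(\mathcal G)=\mathbf E\big[\max_{S\in\mathcal G}v(\mathbf t,S)\big],\qquad \mathrm{FB}=\mathrm{FB}(\mathcal F).$$

The following standard fact shows that it suffices to balance the budget in expectation.

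**Fact 1** *The payments of a valid mechanism can be changed so that it remains valid and they sum to zero at every profile.*

*Proof:* Suppose there are $N\ge2$ agents, with interim payments $\pi_a(t_a)$ and expected net revenue $\Delta\ge0$. Charge agent $a$

$$\pi_a(t_a)-\frac{\Delta}{N}-\frac1{N-1}\sum_{b\ne a}\big(\pi_b(t_b)-\mathbf E[\pi_b]\big).$$

These charges sum to zero, and each interim payment falls by the constant $\Delta/N$. □

### Virtual costs

Consider a seller of one good. Let $c(q)$ be the non-decreasing, left-continuous quantile function of her cost. For $\alpha\in[0,1]$, let

$$C^\alpha(z)=(1-\alpha)\int_0^z c(q)\,dq+\alpha z\,c(z).$$

The *ironed virtual cost* $\psi^\alpha$ is the slope of the greatest convex minorant of $C^\alpha$. It is a non-decreasing function of the cost, and $\int_0^z\psi^\alpha\,dq\le C^\alpha(z)$.

**Theorem 2 (Myerson (1981); Myerson and Satterthwaite (1983))** *Let the probability of sale $y$ be a non-increasing function of $\psi^\alpha$. The smallest payments that make $y$ truthful and individually rational satisfy*

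$$(1-\alpha)\,\mathbf E[c\,y]+\alpha\,\mathbf E[\text{payment}]=\mathbf E[\psi^\alpha y].$$

### Two inequalities for product distributions

Let $t$ be drawn from a product distribution $f$ on a finite space.

**Theorem 3 (Efron–Stein; see Boucheron et al. (2013))** *If each function $Z_j(t)$ does not depend on $t_j$, then $\mathbf{Var}[Z]\le\sum_j\mathbf E[(Z-Z_j)^2]$ for every function $Z(t)$.*

**Theorem 4 (Talagrand (1995, Theorem 3.1.1))** *For a set $A$ with $f(A)>0$, let*

$$d(t,A)=\min_{s^1,s^2\in A}\big|\{j: t_j\notin\{s^1_j,s^2_j\}\}\big|.$$

*Then $\mathbf E[2^{d(t,A)}]\le f(A)^{-2}$.*

## 3 Approximating gains from trade with single-good sellers

In this section seller $j$ owns good $j$ and has cost $c_j=c_j(q_j)$, where $q_j$ is uniform on $[0,1]$. Every assignment of goods to buyers is feasible. The buyers are subadditive over independent items, and the items are the goods.

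We write $b(S)$ for the buyers' total value for $S$. For a price vector $\mathbf p$, we write $p(S)$ for the total price of the goods sold in $S$. Ties between allocations are broken in a fixed order.

We bound $\mathrm{FB}$ by two quantities, $B$ and $\Lambda$ (Lemma 6), and give a mechanism for each (Lemmas 5 and 10).

### 3.1 Virtual costs as prices

Let $\psi_j=\psi_j^1$ and $B=\mathbf E[\max_S (b(S)-\psi(S))]$. The first mechanism is a version of the buyer-offering mechanism of Brustle et al. (2017).

**Lemma 5** *There is a valid dominant-strategy mechanism with gains from trade at least $B$.*

*Proof:* Choose $S$ to maximize $b(S)-\psi(S)$, and charge the buyers VCG payments for this objective. Deleting buyer $i$'s trades leaves a feasible allocation, so she pays at least $\psi(S_i)$.

The sale of good $j$ is non-increasing in $\psi_j$. By Theorem 2, threshold payments to the sellers total $\mathbf E[\psi(S)]$ in expectation, so there is no expected deficit. These payments cover the sellers' costs. Hence $\mathbf E[b(S)-c(S)]\ge B$. □

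To see what $B$ misses, we double the sellers' quantiles, an idea from the analysis of bilateral trade (Deng et al., 2022; Fei, 2022). Set $p_j=c_j(2q_j)$ if $q_j\le1/2$, and withdraw good $j$ otherwise. Let $S^\circ$ maximize $b(S)-p(S)$ over the remaining goods. Define the expected markup

$$\Lambda=\mathbf E[p(S^\circ)-c(S^\circ)].$$

**Lemma 6** $\mathrm{FB}\le 2B+2\Lambda$.

*Proof:* The prices are distributed as the costs of a uniformly random subset of the goods. This subset and its complement have the same distribution. Splitting the first-best allocation between them and using subadditivity gives $\mathbf E[b(S^\circ)-p(S^\circ)]\ge\mathrm{FB}/2$.

Fix everything except $q_j$. Up to a null set, good $j$ is sold in $S^\circ$ exactly when $q_j\le z$, for some $z\le1/2$. We have

$$\int_0^z\psi_j\,dq\le z\,c_j(z)\le\int_z^{2z}c_j(q)\,dq=\int_0^z\big(2c_j(2q)-c_j(q)\big)\,dq .$$

Summing over goods gives $\mathbf E[\psi(S^\circ)]\le\mathbf E[p(S^\circ)]+\Lambda$. Therefore $B\ge\mathbf E[b(S^\circ)-\psi(S^\circ)]\ge\mathrm{FB}/2-\Lambda$. □

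### 3.2 Collecting the markups by pricing

**Definition 4** *A set of goods $T$ is* supported *for a buyer at prices $\mathbf p$ if her value for every $T'\subseteq T$ is at least $p(T')$.*

Whether $T$ is supported depends only on the buyer's signals for the goods in $T$.

**Fact 7** *Every buyer's bundle in $S^\circ$ is supported.*

*Proof:* For $T\subseteq S_i^\circ$, subadditivity and then the optimality of $S^\circ$ give $v_i(T)\ge v_i(S_i^\circ)-v_i(S_i^\circ\setminus T)\ge p(T)$. □

The next lemma is the threshold argument. Its first menu is analyzed as in Chawla et al. (2007). Pairing such a menu with an entry fee follows Babaioff et al. (2020), Chawla and Miller (2016), and Cai and Zhao (2017). An indifferent buyer is taken to buy.

**Lemma 8** *Fix $\mathbf p$, and let good $j$ have a base price $p_j-w_j$ with $w_j\ge0$. Suppose a random set that is always supported for a buyer contains good $j$ with probability $x_j$. Then some menu earns from this buyer, in expectation, at least $\frac18\sum_jw_jx_j$ more than the base prices of the goods she takes.*

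*Proof:* Discard the goods with $x_j=0$. Let $D=\sum_jw_jx_j$, and let $R$ be the largest excess earned by the menus below.

*Unit-demand pricing.* Take $0\le y\le x$ with $\sum_j y_j\le1/2$, and let $H=\sum_jw_jy_j$. The probability $a_j$ that the buyer values $\{j\}$ at $p_j$ or more is at least $x_j$. Offer each good independently with probability $y_j/a_j$ at price $p_j$, and allow at most one purchase.

Good $j$ is offered and acceptable with probability $y_j$, independently across goods. Counting only the outcomes with one such good,

$$R\ge\sum_jw_jy_j\prod_{k\ne j}(1-y_k)\ge H/2 .$$

We may fix the best realization of the offered set. If $\sum_jx_j\le1/2$, taking $y=x$ finishes the proof.

Otherwise choose a threshold $\nu\ge0$ and $y$ with $\sum_jy_j=1/2$, such that $y_j=x_j$ when $w_j>\nu$ and $y_j=0$ when $w_j<\nu$. Then

$$H=\nu/2+\sum_jx_j(w_j-\nu)^+ .$$

*Entry fee.* Let $Z$ be the maximum of $\sum_{j\in T}\min(w_j,\nu)$ over supported sets $T$, and let $\mu=\mathbf E[Z]$. Then

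$$\mu\ge\sum_jx_j\min(w_j,\nu)=D-H+\nu/2 .$$

Let $Z_j$ be the same maximum over sets that avoid $j$. Then $0\le Z-Z_j\le\min(w_j,\nu)$, and the difference is zero for $j$ outside a fixed maximizing set. Theorem 3 gives $\mathbf{Var}[Z]\le\nu\mu$. By Cantelli's inequality, with probability at least $1/2$ we have $Z\ge\mu-\sqrt{\nu\mu}\ge(\mu-\nu)/2$.

Charge the fee $(\mu-\nu)^+/2$ for the right to buy any set at base prices. This right is worth at least $Z$, so $R\ge(\mu-\nu)/4$.

Since $\nu/2\le H$, we conclude that $D\le(\mu-\nu)+H+\nu/2\le4R+2H\le8R$. □

We combine the buyers using balanced prices, as in Feldman et al. (2015).

**Lemma 9** *Fix $\mathbf c\le\mathbf p$ and an allocation rule that always assigns supported bundles and sells good $j$ with probability $x_j$. Some sequence of menus, offered to the buyers in turn, sells only goods with $x_j>0$ and has expected revenue minus cost at least $\frac19\sum_j(p_j-c_j)x_j$.*

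*Proof:* Let $x_{ij}$ be the probability that the rule gives good $j$ to buyer $i$. Set $w_j=8(p_j-c_j)/(8+x_j)$, so that the base price $p_j-w_j$ equals $c_j+w_jx_j/8$.

Offer buyer $i$ the menu of Lemma 8 for the goods still available, with marginals $x_{ij}$. The available set is independent of her type, so the lemma applies.

The base prices contribute $(w_jx_j/8)\Pr[j\text{ is sold}]$ to the profit for each $j$. The excess payments contribute at least $\sum_{i,j}(w_jx_{ij}/8)\Pr[j\text{ is never sold}]$. The total is at least $\sum_jw_jx_j/8$, and $x_j\le1$ gives the claim. □

### 3.3 Making the sellers truthful

The menus of Lemma 9 depend on the costs. To make the sellers truthful, we select the menus using virtual costs.

**Lemma 10** *There is a valid mechanism, dominant-strategy truthful for the buyers, with gains from trade at least $\Lambda/9$.*

*Proof:* Apply Lemma 9 to every realization of $(\mathbf c,\mathbf p)$ and every restriction of the rule $S^\circ$ to a subset of the goods. Together with selling nothing, this gives a finite list of selling procedures. Each has an expected revenue $r$ and a vector $\mathbf y$ of sale probabilities. Let $\Pi(\mathbf z)$ be the maximum of $r-\mathbf z\cdot\mathbf y$ over the list, where $z_j=\infty$ forces $y_j=0$.

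Fix $\alpha<1$ and let $\rho=1-\alpha$. Run the procedure that attains $\Pi(\psi^\alpha)$, breaking ties in a fixed order. Its $y_j$ is non-increasing in $\psi_j^\alpha$, so we can pay the sellers as in Theorem 2. Buyers never pay more than their values. Hence the gains from trade $\Gamma$ and the expected net revenue $\Delta$ satisfy

$$\rho\,\Gamma+\alpha\,\Delta\ge\mathbf E[\Pi(\psi^\alpha)].$$

For any real $\theta$, taking $z=\Pr[c_j\le\theta]$ gives

$$\mathbf E[(\theta-\psi_j^\alpha)^+]\ge\theta z-C_j^\alpha(z)\ge\rho\,\mathbf E[(\theta-c_j)^+].$$

As a function of $z_j$, $\Pi$ is piecewise linear, convex and eventually constant. It therefore equals its value at $\infty$ plus a non-negative combination of functions $(\theta-z_j)^+$. So $\mathbf E[\Pi]$ does not increase when $\psi_j^\alpha$ is replaced by a variable that equals $c_j$ with probability $\rho$ and $\infty$ otherwise.

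Make this replacement independently for each $j$ in turn. Each good is retained with probability $\rho$, so Lemma 9 gives $\mathbf E[\Pi(\psi^\alpha)]\ge\rho\Lambda/9$.

Thus for every $\alpha\in[0,1]$, some mechanism satisfies $(1-\alpha)(\Gamma-\Lambda/9)+\alpha\Delta\ge0$. For $\alpha=1$ it is the one that never trades. Only finitely many mechanisms arise, since each is determined by a map from cost profiles to the list. By the minimax theorem, a lottery over them has both $\Gamma\ge\Lambda/9$ and $\Delta\ge0$. □

Lemmas 5, 6 and 10 give the result of this section.

**Theorem 11** *With single-good sellers and buyers who are subadditive over independent items, some valid mechanism that is dominant-strategy truthful for the buyers has gains from trade at least $\mathrm{FB}/20$.*

## 4 The general case

We now allow any downward-closed $\mathcal F$. Each agent is either additive, or subadditive over independent items. We first express $\mathrm{SB}$ through virtual valuations and treat additive agents. We then show that limiting each non-additive agent to one trade loses only a constant factor and a multiple of $\mathrm{SB}$.

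### Multi-parameter virtual valuations

We use the virtual valuations of Cai et al. (2016), with an additional multiplier for the budget. Distributions are row vectors, and functions of the type are column vectors.

**Definition 5** *Let $\rho\in(0,1]$ and $\alpha=1-\rho$. A matrix $L_a$ indexed by the types of agent $a$ is* admissible *if its off-diagonal entries are non-negative, its rows sum to zero, and $f_aL_a\le\alpha f_a$. The* virtual valuation *of $a$ is*

$$\phi_a(\cdot,S)=v_a(\cdot,S)-L_av_a(\cdot,S),$$

*and the* optimal virtual surplus *is $V=\mathbf E[\max_{S\in\mathcal F}\sum_a\phi_a(t_a,S)]$.*

**Lemma 12** *Every $\rho$ and every choice of admissible matrices satisfy $\rho\,\mathrm{SB}\le V$. For some choice, $\rho\,\mathrm{SB}=V$.*

*Proof:* Consider a valid mechanism with gains from trade $\Gamma$. Let $x_a(t)$ be the interim lottery of agent $a$, and let $u_a(t)\ge0$ be her interim utility. Incentive compatibility says that

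$$v_a(t',x_a(t))-v_a(t,x_a(t))\le u_a(t')-u_a(t).$$

So her expected virtual value is at least her expected value minus $f_aL_au_a$, and $f_aL_au_a\le\alpha\,\mathbf E[u_a]$. The budget constraint says that $\sum_a\mathbf E[u_a]\le\Gamma$. Hence $V\ge\Gamma-\alpha\Gamma=\rho\Gamma$.

For equality, note that $\mathrm{SB}$ is the value of a feasible, bounded linear program in the lotteries and the interim payments. Take optimal multipliers: $\beta\ge0$ for the budget, $\sigma_a(t)\ge0$ for participation, and $\lambda_a(t,t')\ge0$ for the constraint that $t$ does not report $t'$.

Payments are unconstrained, so their coefficients in the Lagrangian vanish:

$$\beta f_a(t)+\sum_{t'}\lambda_a(t',t)=\sum_{t'}\lambda_a(t,t')+\sigma_a(t).$$

Set $\rho=1/(1+\beta)$ and $L_a(t,t')=\rho\lambda_a(t',t)/f_a(t)$ for $t'\ne t$. The identity above becomes $f_aL_a=\alpha f_a-\rho\sigma_a$, so $L_a$ is admissible. By the same identity, the coefficient of $x_a(t)$ in the Lagrangian is

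$$(1+\beta)f_a(t)\,v_a(t,\cdot)-\sum_{t'}\lambda_a(t',t)\big(v_a(t',\cdot)-v_a(t,\cdot)\big)=f_a(t)\,\phi_a(t,\cdot)/\rho .$$

Maximizing the Lagrangian over lotteries gives $\mathrm{SB}=V/\rho$. □

For the rest of this section, fix a choice with $V=\rho\,\mathrm{SB}$. Each $L_a$ generates a Markov chain on types. Define the stochastic matrices

$$P_a^\tau=e^{\tau L_a},\qquad R_a=\int_0^\infty e^{-\tau}P_a^\tau\,d\tau=(I-L_a)^{-1}.$$

**Fact 13** *We have $f_aP_a^\tau\le e^{\alpha\tau}f_a$, $\ \rho f_aR_a\le f_a$, and $R_a\phi_a=v_a$.*

*Proof:* The derivative of $e^{-\alpha\tau}f_aP_a^\tau$ is $e^{-\alpha\tau}(f_aL_a-\alpha f_a)P_a^\tau\le0$. This proves the first claim, and integration gives the second. The third holds because $\phi_a=(I-L_a)v_a$. □

We will generate types through *proxies*, which resemble the surrogates of Hartline et al. (2011). Let $Q$ be a stochastic matrix and $\kappa$ a probability with $\kappa f_aQ\le f_a$.

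1. Draw a proxy $s_a\sim f_a$. Independently, declare the agent *active* with probability $\kappa$.
2. If she is active, draw $t_a$ from $Q(s_a,\cdot)$. Otherwise draw it from $(f_a-\kappa f_aQ)/(1-\kappa)$.

Then $t_a\sim f_a$. We call this the $(Q,\kappa)$ coupling, and we perform it independently for different agents.

### Additive agents

The factor 2 for additive multi-parameter agents should be credited to Bergemann et al. (2026). We claim no novelty for the next lemma, and prove it in the form we need.

**Lemma 14** *If $\mathcal G\subseteq\mathcal F$ is downward-closed and all agents are additive on $\mathcal G$, then $\mathrm{FB}(\mathcal G)\le2\,\mathrm{SB}$.*

*Proof:* Fix $z\in(0,1)$. Let $\tau_a=\ln\frac1z$ for buyers and $\tau_a=\ln\frac1{1-z}$ for sellers. Use the $(P_a^{\tau_a},e^{-\alpha\tau_a})$ coupling for every agent. Let $S^*(\mathbf s)$ be the best allocation in $\mathcal G$ for the proxies, and let

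$$h(z)=\mathbf E\Big[\sum_a(P_a^{\tau_a}\phi_a)(s_a,S^*(\mathbf s))\Big].$$

Keep the trades of $S^*(\mathbf s)$ whose two parties are both active. Virtual valuations are additive on $\mathcal G$, so the expected virtual surplus of this allocation is $z^\alpha(1-z)^\alpha h(z)$. It is at most $V$, and $V\ge0$. Therefore

$$h(z)\le V\Big(\frac1z+\frac1{1-z}\Big)^\alpha\le V\big(z^{-\alpha}+(1-z)^{-\alpha}\big).$$

For every agent, $\int_0^1P_a^{\tau_a}\,dz=R_a$. By Fact 13, integrating over $z$ gives $\mathrm{FB}(\mathcal G)\le2V/\rho=2\,\mathrm{SB}$. □

### Averaging over the active sellers

Fix a downward-closed $\mathcal G\subseteq\mathcal F$. Let $\mathcal G'$ consist of the allocations in $\mathcal G$ in which every non-additive buyer makes at most one trade. Our aim is to bound $\mathrm{FB}(\mathcal G)$ in terms of $\mathrm{SB}$ and $\mathrm{FB}(\mathcal G')$.

Let $\delta=1/\lceil1/\rho\rceil$, so that $\rho/2\le\delta\le\rho$. Let $A$ contain each seller independently with probability $\delta$, and let $S^A$ be the trades of $S$ whose seller is in $A$. For each buyer $i$ define

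$$\hat v_i(t_i,S)=\frac1\delta\,\mathbf E_A\big[v_i(t_i,S^A)\big].$$

For each seller $k$ let $\hat v_k=v_k$, and let $\hat v=\sum_a\hat v_a$. These valuations inherit subadditivity and independent items.

**Lemma 15** *We have $\hat v\ge v$ on $\mathcal G$ and $\hat v=v$ on $\mathcal G'$. Moreover,*

$$\mathbf E\Big[\max_{S\in\mathcal G}\Big(\hat v(\mathbf t,S)-\sum_{\text{buyers }i}(L_i\hat v_i)(t_i,S)\Big)\Big]\le2\,\mathrm{SB}.\tag{1}$$

*Proof:* Assign the sellers independently and uniformly to $1/\delta$ groups. Each group is distributed as $A$, and the groups partition $S$. Subadditivity gives $v_i\le\hat v_i$. Equality holds if buyer $i$ is additive or has at most one trade.

For (1), use the $(R_k,\delta)$ coupling for each seller $k$, and let $A$ be the set of active sellers. Choose $S$ to maximize the expression in (1) at the buyers' types and the sellers' proxies. This choice is independent of $A$. Now consider the allocation $S^A$.

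Conditional on those types and proxies, seller $k$ has expected virtual value $\delta(R_k\phi_k)(s_k,S)=\delta\,v_k(s_k,S)$. Buyer $i$ has expected virtual value $\delta(\hat v_i-L_i\hat v_i)(t_i,S)$. So $\delta$ times the left side of (1) is at most $V=\rho\,\mathrm{SB}\le2\delta\,\mathrm{SB}$. □

### Information rents as a derivative

Let $\mu=(\mu_i)$ assign to each buyer a measure of total mass at most 1 on her types. Consider the market in which, independently, buyer $i$ is *present* with type $t$ with probability $\mu_i(t)$, and is absent with the remaining probability. The sellers keep their original distributions.

Let $W$ be the maximum of $\hat v$ over the allocations in $\mathcal G$ that involve only present buyers, and let $G(\mu)=\mathbf E[W]$.

**Fact 16** *If $n$ is a positive integer and $\mu_i\le n\mu_i'$ for all $i$, then $G(\mu)\le n\,G(\mu')$.*

*Proof:* Assign the present buyers at random to $n$ groups and split the optimal allocation accordingly. Subadditivity gives $G(\mu)\le n\,G(\mu/n)$. Also $G(\mu/n)\le G(\mu')$, because additional buyers can be ignored. □

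Let $\tau^*=\ln10$. For $0\le\tau\le\tau^*$, set

$$\mu_i^\tau=\tfrac1{10}f_iP_i^\tau,\qquad g(\tau)=G(\mu^\tau).$$

Fact 13 gives $\mu_i^\tau\le f_i$. Lemma 15 and Fact 16 give

$$\mathrm{FB}(\mathcal G)\le G(f)\le10\,g(0).\tag{2}$$

**Lemma 17** $g(0)-\frac1{10}\,g(\tau^*)\le\frac95\,\mathrm{SB}$.

*Proof:* Draw $t_i\sim f_i$ and mark buyer $i$ present with probability $\mu_i^\tau(t_i)/f_i(t_i)$. Let $S$ attain $W$. If a present buyer's type changes to $t_i'$ and the set of present buyers is held fixed, then $S$ remains available. Hence

$$\hat v_i(t_i',S)-\hat v_i(t_i,S)\le W(t_i',\mathbf t_{-i})-W(\mathbf t).$$

It follows that $(L_i\hat v_i)(t_i,S)\le(L_iW)(\mathbf t)$, where $L_i$ acts on coordinate $i$. For an absent buyer, $(L_i\hat v_i)(t_i,S)=0$. Using $S$ in (1),

$$2\,\mathrm{SB}\ge\mathbf E\Big[W-\sum_{i\text{ present}}L_iW\Big]=g(\tau)-g'(\tau).$$

The equality is the product rule: $\frac d{d\tau}\mu_i^\tau=\mu_i^\tau L_i$, and each buyer is absent with the constant probability $9/10$. Multiply by $e^{-\tau}$ and integrate over $[0,\tau^*]$. □

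### A covering lemma

By Lemma 17, $\mathrm{SB}$ can be small only if running the chains multiplies the surplus by nearly 10. We now show that with independent items the factor is at most 4, apart from four exceptional items per buyer.

Concentration of the type in Theorem 4 underlies the revenue bounds of Rubinstein and Weinberg (2018). Here we need a coupling in which the number of exceptions is bounded with probability one, so that it can be applied to all buyers at once.

**Lemma 18** *Let $f$ be a product distribution on a finite space, and let $\eta\le10f$ be a distribution. There are jointly distributed $t,s^1,s^2$ such that:*

- *$t$ has distribution $\eta$,*
- *the distributions of $s^1$ and $s^2$ are each at most $2f$, and*
- *at most four coordinates $j$ have $t_j\notin\{s_j^1,s_j^2\}$, with probability one.*

*Proof:* Call $(s^1,s^2)$ a *cover* of $t$ if it meets the last condition. Consider all randomized ways of choosing a cover of $t\sim\eta$. The average $\bar\eta$ of the distributions of $s^1$ and $s^2$ ranges over a non-empty polytope. It suffices to find $\bar\eta\le2f$, since we can then swap $s^1$ and $s^2$ with probability $1/2$.

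Suppose there is none. By separation, some function $\xi\ge0$ has $\mathbf E_{\bar\eta}[\xi]>2\,\mathbf E_f[\xi]$ for every $\bar\eta$ in the polytope. Let $h(t)$ be the minimum of $\max(\xi(s^1),\xi(s^2))$ over covers of $t$. Choosing the minimizing covers shows that $\mathbf E_\eta[h]>2\,\mathbf E_f[\xi]$.

Fix $\theta\ge0$, and let $A=\{\xi\le\theta\}$ and $a=f(A)$. We claim that $\eta(h>\theta)\le2(1-a)$. This is trivial for $a<1/2$. For $a\ge1/2$, the event $h(t)>\theta$ is the event $d(t,A)\ge5$. Markov's inequality for $2^{d(t,A)}-1$ and Theorem 4 give

$$\eta(h>\theta)\le10\cdot\frac{a^{-2}-1}{31}=\frac{10}{31}\cdot\frac{1+a}{a^2}\,(1-a)\le\frac{60}{31}(1-a).$$

Integrating the claim over $\theta$ gives $\mathbf E_\eta[h]\le2\,\mathbf E_f[\xi]$, a contradiction. □

**Lemma 19** $g(\tau^*)\le4\,g(0)+4\,\mathrm{FB}(\mathcal G')$.

*Proof:* Under $\mu^{\tau^*}$, buyer $i$ is present with probability $1/10$, and her type then has distribution $f_iP_i^{\tau^*}\le10f_i$. For each present non-additive buyer, draw $(s_i^1,s_i^2)$ given $t_i$ as in Lemma 18, independently across buyers.

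Partition an allocation that attains $W$ into six parts.

- $S^1$ holds the trades of non-additive buyers $i$ whose item has the same signal in $t_i$ and $s_i^1$.
- $S^2$ holds their remaining trades whose item has the same signal in $t_i$ and $s_i^2$.
- What is left consists of at most four trades per non-additive buyer, and all trades of additive buyers. Split it into four allocations in $\mathcal G'$.

By subadditivity, $W$ is at most the sum of $\hat v$ over these parts.

For $\ell\in\{1,2\}$, the value of $S^\ell$ does not change if the additive buyers are removed and each other present buyer's type is replaced by $s_i^\ell$. In the resulting market the agents are independent, and each buyer's measure is at most $2f_i/10$. By Fact 16, the expected value of $S^\ell$ is at most $2\,g(0)$.

On each of the last four parts, $\hat v=v$. Since $\mu_i^{\tau^*}\le f_i$, the absent buyers can be assigned types so that the whole profile has its original distribution. So each of these parts has expected value at most $\mathrm{FB}(\mathcal G')$. □

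**Corollary 20** $\mathrm{FB}(\mathcal G)\le30\,\mathrm{SB}+\frac{20}3\,\mathrm{FB}(\mathcal G')$.

*Proof:* Lemmas 17 and 19 give $\frac35\,g(0)\le\frac95\,\mathrm{SB}+\frac25\,\mathrm{FB}(\mathcal G')$. Now apply (2). □

### The approximation

The argument above did not use the signs of the valuations, so it also holds with buyers and sellers exchanged. Applying it once to each side gives our main theorem.

**Theorem 21** *Suppose that each agent is either additive, or subadditive over independent items. Then $\mathrm{FB}\le320\,\mathrm{SB}$. If all agents on one side are additive, then $\mathrm{FB}\le44\,\mathrm{SB}$. Both guarantees are met by valid mechanisms whose payments always sum to zero.*

*Proof:* Obtain $\mathcal F'$ from $\mathcal F$ by limiting each non-additive buyer to one trade. Obtain $\mathcal F''$ from $\mathcal F'$ by limiting each non-additive seller in the same way. Every agent is additive on $\mathcal F''$. Therefore

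$$\begin{aligned}
\mathrm{FB}(\mathcal F'')&\le2\,\mathrm{SB} &&\text{Lemma 14}\\
\mathrm{FB}(\mathcal F')&\le\big(30+\tfrac{20}3\cdot2\big)\mathrm{SB}=\tfrac{130}3\,\mathrm{SB} &&\text{Corollary 20 for sellers}\\
\mathrm{FB}(\mathcal F)&\le\big(30+\tfrac{20}3\cdot\tfrac{130}3\big)\mathrm{SB}\le320\,\mathrm{SB} &&\text{Corollary 20 for buyers.}
\end{aligned}$$

If one side is additive, a single application of Corollary 20 suffices, and $130/3<44$. Fact 1 gives the last statement. □

**Corollary 22** *Theorem 21 holds for standard Borel type and signal spaces with integrable valuations, with incentive compatibility and individual rationality on a set of types of probability one.*

*Proof:* Take refining finite partitions that generate each signal space, or the whole type space for an additive agent. Let $X_a^n$ be the conditional expectation of the vector $X_a=v_a(t_a,\cdot)$ given the cells at stage $n$. This preserves additivity, subadditivity and independent items. Also $X_a^n\to X_a$ in $L^1$, so the first best converges.

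Take a second-best mechanism for stage $n$, with allocation rule $x^n$ and interim lotteries $x_a^n$. Let $U_a^n(z)$ be the best utility that a valuation vector $z$ can obtain from agent $a$'s interim menu or by staying out. These functions are non-negative and 1-Lipschitz in the maximum norm. The budget constraint bounds $\mathbf E[U_a^n(X_a^n)]$ uniformly in $n$.

Along a subsequence, therefore, $U_a^n\to U_a$ locally uniformly and $x^n\to x$ in the weak-star topology of $L^\infty$. The inequalities

$$U_a^n(z)\ge U_a^n(X_a^n)+x_a^n\cdot(z-X_a^n)$$

pass to the limit almost surely for all rational $z$, and hence for all $z$. So $x$ with the payments $x_a\cdot X_a-U_a(X_a)$ is incentive compatible and individually rational. The gains from trade and the expected utilities converge, so the budget constraint and the approximation hold in the limit. Fact 1 applies unchanged. □

## 5 Correlated items

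Theorem 21 allows correlation for additive agents, so it is natural to ask whether subadditive agents need independent items. They do, even in the setting of Section 3.

**Theorem 23** *For every integer $K\ge2$ there is a market with $m=K\,8^K$ single-good sellers and one monotone submodular buyer in which $\mathrm{FB}\ge K^2$ and $\mathrm{SB}\le53K$.*

*Proof:* Every agent has a type $k\in\{1,\dots,K\}$, with $f(k)=2^{-k}$ for $k<K$ and $f(K)=2^{1-K}$. Let $\rho=1/K$, $\alpha=1-\rho$ and $\gamma=1+1/\alpha$. Then $2^k\le\gamma^k\le e\,2^k$ for $k\le K$, and so $K\le\mathbf E[\gamma^k]\le e(K+1)$.

*The market.* Let $N=8^K$, $H=(K+6)\gamma^{2K}$ and $M=mH$. The sellers form groups $\ell=1,\dots,K$ of size $N$. A seller of type $k$ in group $\ell$ has cost $M-\gamma^{\ell+k}/N$.

For a set of goods $S$, let $n_k(S)$ be the number of pairs in $S$ from different groups, plus the number of goods in $S$ from groups above $k$. The buyer of type $k$ values a non-empty set $S$ at

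$$M|S|-H\,n_k(S)+6\max_{\ell:\ S\text{ meets group }\ell}(\gamma^k-\gamma^\ell)^+ .$$

Each term is submodular, and the choice of $M$ makes the sum monotone. If the buyer of type $k$ takes all of group $k$, the expected gains are $\mathbf E[\gamma^k]^2$. Hence $\mathrm{FB}\ge K^2$.

*The virtual valuations.* For every agent, let $L$ move type $k<K$ to $k+1$ at rate $\alpha$. Then $fL\le\alpha f$, so $L$ is admissible. The operator $I-L$ maps the function $\gamma^k$ to $Z(k)=\gamma^K\mathbf 1[k=K]$, which has mean at most 6 and variance at most $16\cdot2^K$.

A seller of type $k$ in group $\ell$ thus has virtual cost $M-\gamma^\ell Z(k)/N$. Let $\bar Z_\ell$ be the average of $Z$ over group $\ell$, and let $Y=\sum_\ell(\bar Z_\ell-6)^+$. Each $\bar Z_\ell$ has standard deviation at most $4\cdot2^{-K}$, so $\mathbf E[Y]\le4K2^{-K}$.

*The virtual surplus.* Let the buyer have type $k$. Her value is non-decreasing in her type, so her virtual value is at most her value. By the choice of $H$, any set with $n_k(S)>0$ has non-positive virtual surplus.

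Any other non-empty set lies within one group $\ell\le k$. The buyer's virtual value for it is $M|S|+6Z(k)-6\gamma^\ell$. Its virtual surplus is therefore at most

$$6Z(k)+\gamma^\ell(\bar Z_\ell-6)\le6Z(k)+\gamma^kY .$$

The buyer's type is independent of $Y$, and $K(K+1)2^{-K}\le3/2$. Hence $V\le36+4eK(K+1)2^{-K}\le53$. Lemma 12 gives $\mathrm{SB}\le V/\rho\le53K$. □

## 6 Conclusions

In complement-free markets with independent items, the second best is within a constant factor of the first best. Several questions remain.

- What is the right constant? It is at most 320, and bilateral trade shows that it is at least 2 (Liu et al., 2026a).
- Can all agents be given dominant strategies? Theorem 11 does so for the buyers only, and Theorem 21 is Bayesian.
- Can a constant approximation be computed in polynomial time from samples and demand queries? The linear program in Lemma 12 ranges over all type profiles and allocations.
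- How much correlation can be tolerated? For finite type spaces, Section 4 uses independence among an agent's signals only in Lemma 18. Any class of distributions with a similar covering property would give a constant.
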